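\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}} \newcommand{\Aut}{\on{Aut}}
\newcommand{\End}{\on{End}} \newcommand{\GL}{\on{GL}}
\newcommand{\Four}{\on{Four}} \newcommand{\CC}{\on{CC}}
\newcommand{\BA}{\mathbb A} \newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P} \newcommand{\Fq}{\mathbb F_q}
\newcommand{\cA}{\mathcal A} \newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E} \newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G} \newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O} \newcommand{\cW}{\mathcal W}
\newcommand{\fn}{\mathfrak n} \newcommand{\fp}{\mathfrak p}

\begin{document}

\title{Cusp forms on the compact part of $\Bun_n$}
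\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the unramified absolutely cuspidal eigenforms on $\GL(n)$, over a
function field of genus $g$ and characteristic $p>2n$, by
$C^gq^{n(n-1)g/4+C}$ times their $L^2$-norm on the bundles of bounded
instability. We show that the exponent $n(n-1)/4$ is attained on
hyperelliptic curves.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Given a cuspidal Hecke eigenform $f$ on $\GL(n)$, the sup-norm problem asks by
how much the values of $f$ can exceed its root mean square $\|f\|_2$. Since $f$
has large peaks on the way to the cusp~\cite{bt}, one usually restricts it to a
compact part of the automorphic quotient. In terms of the volume $\mathsf V$ of
the quotient, the trivial bound is $\mathsf V^{1/2}$. Over $\mathbb Q$, for
$n=2$ and squarefree level, the amplification method of~\cite{is} gives
$\mathsf V^{1/3+\varepsilon}$~\cite{ht}, and the theta correspondence gives
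$\mathsf V^{1/4+\varepsilon}$~\cite{kns}. In higher rank, small power savings
were obtained in~\cite{bm} (spectral aspect) and~\cite{to} (level aspect).
In the opposite direction, large values on compact sets are produced by
periods~\cite{rs,brm}.

Over function fields, W.~Sawin~\cite{saw} recast the problem as a question about
the stalks of Hecke eigensheaves, to be answered through their characteristic
cycles. He carried this out for $\GL(2)$ over $\Fq(T)$ and squarefree level. He
posed the problem for general curves and groups in~\cite[Section~1.1]{saw}, and
named two obstacles. The characteristic cycle has to be found in characteristic
$p$. Then one needs its polar multiplicities, which depend on the complicated
variety of nilpotent Higgs fields on a given bundle.

We find the exponent for all $\GL(n)$ in the everywhere unramified case. Here
the volume $\mathsf V\approx q^{(n^2-1)g}$ grows with the genus $g$. The compact
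part $\Bun_n^{\le R}$ consists of the bundles whose Harder--Narasimhan slopes
differ by at most $R$. Let $\mathsf S_R(q,g)$ be the maximum of $|f(M)|/\|f\|_2$
over all curves of genus $g$ over $\Fq$, all unramified absolutely cuspidal
eigenforms $f$ with unitary central character, and all
$M\in\Bun_n^{\le R}(\Fq)$. We prove (Theorems~\ref{upper} and~\ref{lower}) that
\begin{equation}\label{main}
\log_q\mathsf S_R(q,g)=\frac{n(n-1)}4\,g+O_{n,R}\Big(1+\frac g{\log q}\Big)
\end{equation}
if $p>2n$, $R\ge n\cdot n!$ and $g\ge n(n+1)$. The upper bound holds for all
$R\ge0$ and $g\ge2$. Thus the true size is $\mathsf V^{n/(4n+4)}$, for instance
$\mathsf V^{1/6}$ for $n=2$. As in~\cite{saw}, the exponent has an error
$O(1/\log q)$, so the result is of interest for a fixed large $q$ and
$g\to\infty$. We do not treat ramified forms, nor the forms induced from an
extension of the constant field.

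We go around the first obstacle by working in characteristic $0$, where
D.~Gaitsgory and S.~Raskin~\cite{gr1} identified the characteristic cycle with
the global nilpotent cone. Passing to characteristic $p$ by nearby cycles is the
method of~\cite{grp}. We only need an inequality for this passage, and prove it
in Section~\ref{stalks}. As for the second obstacle, $\Bun_n$ has charts of
dimension $O(g)$ in which the nilpotent cone has equations of bounded degree, so
B\'ezout's theorem suffices. The exponent itself comes from Clifford's theorem
and the Kirillov form along a nilpotent Higgs field. This is the subject of
Section~\ref{appl}.

The lower bound is proved in Section~\ref{hyper}, following the idea
of~\cite{rs}. On a hyperelliptic curve, the Galois period~\cite{fl} of a
suitable form is large, and Iwahori--Hecke operators move the resulting large
value into the compact part. The expected answer for other groups is stated in
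Conjecture~\ref{other}.

\subsection{Conventions}
We fix $n\ge2$ and $R\ge0$. The letter $C$ denotes constants depending only on
$n$ and $R$. The field $\Fq$ has characteristic $p>2n$ and algebraic closure
$k$. We identify $\overline{\mathbb Q}_\ell$ with $\BC$. The curve $X/\Fq$ is
smooth, projective and geometrically connected, of genus $g\ge2$, with canonical
bundle $\Omega$.

Let $E$ be a geometrically irreducible local system of rank $n$ on $X$, with
determinant of finite order. By~\cite{laf}, it is pure of weight $0$ and
corresponds to a cuspidal eigenform $f_E$ on $\Bun_n(\Fq)$. Up to scalars and
twists by characters of the degree, the $f_E$ are all the unramified eigenforms
that are {\em absolutely cuspidal}, i.e.\ remain cuspidal over all extensions of
$\Fq$. The norm $\|f_E\|_2$ is taken on the bundles of a fixed degree, for the
probability measure proportional to $1/|\Aut M|$. We will see that the degree
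does not matter.

A {\em constituent} of a perverse sheaf is a simple subquotient. We write
$b(\cG,x)=\sum_i\dim\mathcal H^i(\cG)_x$.

\section{Stalks of nearby cycles}
\label{stalks}

\subsection{Review of~\cite{saw}}
The global nilpotent cone $\Lambda\subset T^*\Bun_n$ is the scheme-theoretic zero
fiber of the Hitchin map. Over $\BC$ it is Lagrangian~\cite{la1}. Let $\nu(M)$
be the dimension of the variety of nilpotent elements of
$H^0(X_k,\End M\otimes\Omega)$. We rely on the following known results.

\begin{thm}
\label{known}
a) {\em \cite{fgv,ga}} There is a Hecke eigensheaf $\Aut_E$ on $\Bun_n$ with
eigenvalue $E$, perverse and geometrically simple on each connected component.
Its pullback under $(y,M)\mapsto M(y)$ is $\det E\boxtimes\Aut_E$. The same holds
for an irreducible local system on a complex curve. Over $\Fq$ the sheaf
$\Aut_E$ is pure of weight $0$.

b) {\em \cite[Corollary~14.4.10]{agk}} For $p>n$ the singular support of
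$\Aut_E$ lies in $\Lambda$. Hence, by~{\em\cite[Proposition~1.2]{saw}},
$\mathcal H^i(\Aut_E)_M=0$ for $i>\nu(M)-n^2(g-1)$.

c) {\em \cite[Section~0.4]{gr1}} On a complex curve of genus at least $2$, the
characteristic cycle of the eigensheaf of an irreducible local system is
$[\Lambda]$.
\end{thm}

Part c) is deduced in~\cite{gr1} from the geometric Langlands equivalence, whose
proof is completed in~\cite{gr5}. The equivalence also shows that an eigensheaf
is determined by its irreducible eigenvalue, up to tensoring with a complex of
vector spaces. So c) applies to the sheaf in a).

By a) and b), the trace function $t_E$ of $\Aut_E$ satisfies
\begin{equation}\label{trace}
|t_E(M)|\le b(\Aut_E,M)\,q^{(\nu(M)-n^2(g-1))/2}.
\end{equation}
We have to estimate $b(\Aut_E,M)$ and $\nu(M)$. The rest of this section
prepares the first estimate.

\subsection{Setup}
Let $\cG$ be a perverse sheaf on $\BP^N$ over an algebraically closed field, and
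let $P_i$ be a general linear subspace of codimension $i$ (empty for $i>N$).
Then $\cG|_{P_i}[-i]$ is perverse. In the spirit of~\cite{qst}, we measure $\cG$
by
$$
e_i(\cG)=(-1)^i\chi(P_i,\cG),\qquad c_i=e_i+2e_{i+1}+e_{i+2},\qquad
c=\sum_{i\ge0}c_i.
$$
These numbers are additive in exact sequences, and unchanged by pushforward
under a linear embedding. Also, $c_i(\cG|_{P_1}[-1])=c_{i+1}(\cG)$.

We have $c_i(\cG)\ge0$. It suffices to see this for $i=0$. For general
hyperplanes $H,H'$, the number $c_0(\cG)$ is the Euler characteristic of
$H^\bullet(\BP^N-H,H'-H;\cG)$. By Beilinson's basic lemma~\cite[Lemma~3.3]{be},
this cohomology is concentrated in degree $0$.

\subsection{Specialization}
Let $S$ be a strictly henselian trait with residue field $k$ and geometric
generic point $\bar\eta$. The nearby cycles functor $\Psi$ takes perverse sheaves
on the generic fiber to perverse sheaves on the special fiber, and is exact. It
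commutes with smooth pullback, proper pushforward and exterior
products~\cite[Section~4]{il}.

\begin{lem}
\label{semi}
For a perverse sheaf $\cG$ on the generic fiber of $\BP^N_S$, we have
$c(\Psi\cG)\le c(\cG)$.
\end{lem}

\proof
We show that $e_i(\Psi\cG)\le e_i(\cG)$. Let $Y\to S$ be the Grassmannian of
subspaces of codimension $i$, and let $\on{Rad}$ be the pull-push from $\BP^N$ to
$Y$ along the incidence variety. It commutes with $\Psi$.

The strict localization of $Y$ at the generic point $\xi$ of $Y_k$ is a trait
with the same uniformizer as $S$. So its base change to $\bar\eta$ is the
spectrum of a field whose Galois group $\Gamma$ is pro-$p$. The stalk of
$\Psi\on{Rad}\cG$ at $\xi$ is the cohomology of $\Gamma$ with coefficients in the
generic stalk of $\on{Rad}\cG$. Taking $\Gamma$-invariants is exact, so
$$
\dim H^j(P_i,\Psi\cG)\le\dim H^j(P_i,\cG)\qquad\text{for all }j.
$$
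By the weak Lefschetz theorem, $H^j(P_i,-)$ equals $H^j(\BP^N,-)$ for $j<-i$,
and $H^{j+2i}(\BP^N,-)$ for $j>-i$. Since
$H^\bullet(\BP^N,\Psi\cG)=H^\bullet(\BP^N,\cG)$, the inequality can be strict only
for $j=-i$. This degree enters $e_i$ with the sign $+$.
\qed

\medskip
The next lemma is a crude global form of the inequalities of~\cite{ma,saw2}.

\begin{lem}
\label{stalk}
For a perverse sheaf $\cG$ on $\BP^N_k$ and $x\in\BP^N(k)$, we have
$b(\cG,x)\le c(\cG)$.
\end{lem}

\proof
We argue by induction on $N$, the case $N=0$ being clear. Since $b$ is
subadditive and $c$ is additive, we may take $\cG$ simple. Choose a hyperplane
$H=\{l=0\}$ through $x$. If $\cG$ is supported on $H$, we are done by induction.
Otherwise $\cG|_H[-1]$ is perverse.

Choose a general hyperplane $H'=\{l'=0\}$ not containing $x$. The hyperplanes
$\{l=tl'\}$ form a trivial $\BP^{N-1}$-bundle over the $t$-line. Restrict
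$\cG[-1]$ to its generic fiber, and let $\cG'$ be the nearby cycles at $t=0$, a
perverse sheaf on $H$. The generic fiber is a general hyperplane, so
Lemma~\ref{semi} gives $c(\cG')\le c(\cG)-c_0(\cG)\le c(\cG)$.

The total space of the family maps isomorphically to $\BP^N$ over the complement
of $H'$. So on $H-H'$ we have a morphism $\cG|_H[-1]\to\cG'$ whose cone is the
perverse sheaf of vanishing cycles of $l/l'$. This morphism is therefore
injective. Hence $b(\cG,x)\le\sum b(\cG'',x)$, the sum over the constituents of
$\cG'$ with multiplicities. By induction this sum is at most $c(\cG')$.
\qed

\subsection{A bound by the characteristic cycle}
From now on $S$ is the spectrum of the ring of Witt vectors of $k$, and we
identify $\bar\eta$ with $\on{Spec}\BC$. The degree of a cycle in an affine
space means the degree of its projective closure.

\begin{thm}
\label{degree}
Let $\cF$ be a perverse sheaf on the generic fiber of $\BA^N_S$, with
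characteristic cycle $\CC(\cF)$ in $T^*\BC^N=\BC^{2N}$. For any $x\in\BA^N(k)$,
$$
\sum_\cG b(\cG,x)\le4(N+1)^2\deg\CC(\cF),
$$
where $\cG$ runs through the constituents of $\Psi\cF$ with multiplicities.
\end{thm}

\proof
Let $j:\BA^N\hookrightarrow\BP^N$. Then $j_!\cF$ is perverse, and by
Lemmas~\ref{stalk} and~\ref{semi} the sum is at most
$c(\Psi j_!\cF)\le c(j_!\cF)$. So it suffices to prove
$|e_i(j_!\cF)|\le(N+1)\deg\CC(\cF)$.

Write $\CC(\cF)=\sum m_Z[\Lambda_Z]$, where $\Lambda_Z$ is the conormal variety
of $Z$ and $m_Z\ge0$. By Kashiwara's index formula, the stalkwise Euler
characteristic of $\cF$ is $\sum(-1)^{\dim Z}m_Z\on{Eu}_Z$, where $\on{Eu}_Z$ is
the local Euler obstruction. The restriction of $\on{Eu}_Z$ to a general affine
subspace is the Euler obstruction of the slice. Hence $e_i(j_!\cF)$ is a sum of
the terms $\pm m_Z\int\on{Eu}_{Z\cap P_i}\,d\chi$.

By~\cite[Theorem~3.4]{stv}, such an integral is an alternating sum of at most
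$N+1$ numbers. Each of them counts the critical points of a general linear
function $l$ on $Z_{\rm reg}\cap A$, for a general affine subspace $A$ of some
dimension. These critical points give isolated points of the intersection of
$\Lambda_Z$ with the affine subspace $A\times(dl+A^\perp)$. So there are at most
$\deg\Lambda_Z$ of them.
\qed

\section{Applications to Hecke eigensheaves and cusp forms}
\label{appl}

\subsection{Lifting the eigensheaf}
Lift $X_k$ to a smooth projective curve $\tilde X\to S$ with a section $x_0$.
The local system $E$ extends to $\tilde X$. Its restriction $\tilde E$ to the
generic fiber is geometrically irreducible, since the specialization map of
fundamental groups is onto.

\begin{lem}
\label{lift}
On any open substack of $\Bun_{n,k}$ of finite type, $\Aut_E$ is a subquotient
of $\Psi\Aut_{\tilde E}$.
\end{lem}

\proof
We recall Laumon's construction from~\cite[Section~3]{fgv}. It uses open
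substacks $\cC_i$ of the stacks of coherent sheaves of rank $i$ and large
degree. They are defined by the absence of nonzero maps to a fixed line bundle
of large degree. Over $\cC_i$ we have dual vector bundles $\cE_i$ and
$\cE_i^\vee$, with fibers $\on{Hom}(\Omega^{i-1},M)$ and
$\on{Ext}^1(M,\Omega^i)$. The injective maps form an open substack
$j_i:\cE^0_i\hookrightarrow\cE_i$, which is also open in $\cE_{i-1}^\vee$. All
of this is defined over $S$.

The sheaf $\cF_{E,1}$ on $\cE_1^0$ is the shifted pullback of Laumon's sheaf
$\cL_E$ on $\cC_0$. For $i<n$,
$$
\cF_{E,i+1}=\Four(j_{i!*}\cF_{E,i})|_{\cE^0_{i+1}},
$$
and $j_{i!*}=j_{i!}$ here by the cleanness theorem of~\cite{fgv,ga}. These
sheaves are simple in each degree. Over the locus of vector bundles, $\cF_{E,n}$
is the shifted pullback of $\Aut_E$. All the sheaves are equivariant for
dilations, which are induced by the scalar automorphisms of $M$. So on the
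generic fiber we may use the homogeneous Fourier transform of~\cite{la2}. Under
the Riemann--Hilbert correspondence it is the Fourier transform of $D$-modules.

We claim that $\Four$ commutes with $\Psi$ on the Grothendieck group of
dilation-equivariant complexes on a vector bundle $\cE\to\cC$ of rank $r$. Let
$\iota$ be the zero section and $j$ its complement. Let
$\sigma:\cE-\cC\to\BP\cE$, $a:\BP\cE\to\cC$ and $a':\BP\cE^\vee\to\cC$ be the
projections. Any class has the form $(A,B):=j_!\sigma^*A+\iota_*B$. The usual
comparison with the Radon transform (see~\cite[Section~1]{la2}) reads, in any
characteristic and without Tate twists,
$$
\Four(A,B)=(-1)^r\big(\on{Rad}A+a'^*(B-a_*A),\ B\big).
$$
The right side involves only smooth pullbacks and proper pushforwards. Moreover,
$\Psi$ commutes with $j_!\sigma^*$. Indeed, on the blowup of the zero section
this functor is locally an exterior product with the extension by zero of the
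constant sheaf from $\mathbb G_m$ to $\BA^1$. The claim follows. Since $\Four$ and
$\Psi$ are exact, $\Four\Psi\cG$ and $\Psi\Four\cG$ have the same constituents
for an equivariant perverse sheaf $\cG$.

Now $\cL_E$ is the intermediate extension of a local system on the locus of
multiplicity-free torsion sheaves, and this local system extends over $S$. So
$\cL_E$ is a constituent of $\Psi\cL_{\tilde E}$. Such a relation is preserved by
smooth pullback, open restriction, intermediate extension and, by the claim,
$\Four$. Hence $\cF_{E,n}$ is a constituent of $\Psi\cF_{\tilde E,n}$.

The map $\cE^0_n\to\cC_n$ is smooth with connected fibers, so the lemma holds on
$\cC_n\cap\Bun_n$. Any open substack of finite type is carried into this one by
a twist by a large multiple of $x_0$, and the twist preserves both eigensheaves.
\qed

\subsection{Unipotent charts}
Let $M\in\Bun_n^{\le R}(k)$. A tensor product of two semistable bundles is
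semistable when the sum of their ranks is at most $p+1$~\cite{imp}. As $p>2n$,
\begin{equation}\label{slopes}
\text{all the Harder--Narasimhan slopes of $\End M$ lie in $[-R,R]$.}
\end{equation}

\begin{lem}
\label{flag}
$M$ has a complete flag of subbundles, with successive quotients
$L_1\subset M,\ L_2,\dots,L_n$, such that

a) $2g\le\deg L_{i+1}-\deg L_i\le Cg$ for all $i$;

b) every Higgs field on $M$ preserving the flag is scalar.
\end{lem}

\proof
After a twist, the least slope of $M$ lies in $[0,1)$. By~\eqref{slopes},
$a:=h^0(\End M\otimes\Omega)\le Cg$. A nonscalar Higgs field is nonscalar at
almost every point, and so moves some line in the fiber there. Imposing one line
at a time, we find distinct points $y_1,\dots,y_a$ and lines
$l_j\subset M_{y_j}$ such that only the scalar Higgs fields preserve all $l_j$.

Let $M'\subset M$ be the subsheaf of sections whose value at each $y_j$ lies in
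$l_j$. It contains $M(-\sum y_j)$, so its slopes are at least $-a$. Set
$d_i=a+2g(n-i)$ for $i<n$. Then $M'(d_1x_0)$ is globally generated, of rank at
least $2$. Its general section has no zeros, and has nonzero image in each
$l_j$. This gives a subbundle $L_1=\cO(-d_1x_0)$ of $M$ with fibers $l_j$, and
b) follows.

All quotients of $M$ have nonnegative slopes. So in the same way we can choose
$L_i=\cO(-d_ix_0)$ for $1<i<n$. Finally, $\deg L_n=\deg M+\sum d_i$ lies
between $0$ and $Cg$.
\qed

\medskip
Lift the $L_i$ to $\tilde X$, and set $M_0=\bigoplus L_i$. Choose a formal
coordinate $t$ along $x_0$, and trivialize the $L_i$ on the formal neighborhood
of $x_0$. Put $m=2g+\deg L_n-\deg L_1$. Consider the upper unitriangular
matrices $u$ whose entries above the diagonal are linear combinations of
$t^{-1},\dots,t^{-m}$. They form an affine space $\BA^N_S$, with
$N=m\binom n2\le Cg$.

Let $M_u$ be obtained from $M_0$ by replacing the lattice $\cO[[t]]^n$ at $x_0$
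with $u\,\cO[[t]]^n$. It has a flag with quotients $L_i$. We get a morphism
$h:\BA^N_S\to\Bun_{n,S}$, $u\mapsto M_u$.

\begin{lem}
\label{chart}
a) The flagged bundle $M$ is isomorphic to $M_{u_0}$ for some $u_0\in\BA^N(k)$.

b) At any geometric point $u$, the kernel of the codifferential of $h$ consists
of the Higgs fields preserving the flag of $M_u$. It contains no nonzero
nilpotent Higgs field.
\end{lem}

\proof
For $i<j$ we have $H^1(L_j^{-1}L_i(mx_0))=0$. So the polar parts of order at most
$m$ span $H^1(L_j^{-1}L_i)$. It follows that columns of such polar parts
represent all extensions of $L_j$ by the bundle built from the first $j-1$
columns. Induction on $j$ gives a).

Let $\fn_u\subset\End M_u$ consist of the endomorphisms strictly lowering the
flag. The differential of $h$ sends $v$ to the class of $vu^{-1}$, and so factors
through $H^1(\fn_u)$. It maps onto $H^1(\fn_u)$, as one sees on the graded pieces
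of the filtration by distance from the diagonal. By Serre duality the kernel of
the codifferential is $H^0(\fn_u^\perp\otimes\Omega)$, as stated. A nilpotent
element of it lies in $H^0(\fn_u\otimes\Omega)$, which is zero by
Lemma~\ref{flag}a).
\qed

\begin{prop}
\label{betti}
For $M\in\Bun_n^{\le R}(k)$ we have $b(\Aut_E,M)\le C^g$.
\end{prop}

\proof
By Lemma~\ref{chart}b), $h_\BC$ is noncharacteristic for $\Lambda$. So
$\cF=h^*\Aut_{\tilde E}[N-n^2(g-1)]$ is perverse. Let
$Z=\BA^N_\BC\times_{\Bun_n}\Lambda$. The codifferential $Z\to T^*\BC^N$ is finite
with isotropic image, so $Z$ has the expected pure dimension $N$. By
Theorem~\ref{known}c) and~\cite[Proposition~9.4.3]{ks}, $\CC(\cF)$ is the
pushforward of the Gysin pullback $h^![\Lambda]$. Intersection multiplicities
are bounded by lengths~\cite[Proposition~7.1]{fu}, so $h^![\Lambda]\le[Z]$.

The scheme $Z$ classifies the triples $(u,\phi,\xi)$, with
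$\phi\in H^0(\End M_0\otimes\Omega(nmx_0))$ and $\xi\in(\BC^N)^*$, such that
\begin{itemize}
\item $u^{-1}\phi u$ has no pole at $x_0$;
\item the nonleading coefficients of the characteristic polynomial of $\phi$
vanish;
\item $\xi(v)=\on{Res}_{x_0}\on{tr}(\phi vu^{-1})$ for all $v$.
\end{itemize}
The entries of $u^{-1}$ have degree at most $n-1$ in $u$. So these are equations
of degree at most $n+1$, in at most $Cg$ variables. B\'ezout's theorem, applied
to $\on{codim}Z$ general linear combinations of them, gives $\deg[Z]\le C^g$.
The linear projection $(u,\phi,\xi)\mapsto(u,\xi)$ does not raise the degree.
Thus $\deg\CC(\cF)\le C^g$.

Choose $y=(y_1,\dots,y_g)\in X(k)^g$ with distinct coordinates and
$H^0(\Omega(-\sum y_i))=0$. Consider
$$
h':\BA^N_S\times_S\tilde X^g\to\Bun_{n,S},\qquad
(u,y')\mapsto M_u\big(\textstyle\sum y'_i\big).
$$
A covector killed by the codifferential of $h'$ at $(u_0,y)$ is a scalar Higgs
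field $\omega\cdot\on{Id}$, by Lemmas~\ref{chart}b) and~\ref{flag}b). It also
satisfies $n\omega(y_i)=0$ for all $i$, so it is zero. Hence $h'$ is smooth near
$(u_0,y)$, and there $h'^*$ commutes with $\Psi$.

By Lemma~\ref{lift} and Theorem~\ref{known}a), a shift of $h'^*\Aut_E$ is near
this point a subquotient of $\Psi\cF\boxtimes(\det E)^{\boxtimes g}[g]$. Therefore
$b(\Aut_E,M)\le\sum b(\cG,u_0)$, the sum over the constituents of $\Psi\cF$.
It remains to apply Theorem~\ref{degree}.
\qed

\subsection{Nilpotent Higgs fields}

\begin{prop}
\label{clifford}
For $M\in\Bun_n^{\le R}(k)$ we have $\nu(M)\le\binom n2(g+1+R)$.
\end{prop}

\proof
Take an irreducible component of the variety of nilpotent Higgs fields on $M$.
Let $Y$ be a smooth dense open subset of it, over which the cokernels of all
powers of the universal Higgs field are flat. The kernels of these powers then
form a family of flags of subbundles of $M$, parametrized by $Y$. Fix
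$\phi\in Y$. Let $\fn\subset\fp\subset\End M$ be the nilradical and the parabolic
of the flag $(\ker\phi^i)$, and let $r=\on{rk}\fn\le\binom n2$. Consider the
subsheaf
$$
\cW=[\End M,\phi]+\fn\otimes\Omega\ \subset\ \End M\otimes\Omega.
$$
A tangent vector $\dot\phi\in T_\phi Y$ gives a first order deformation of the
flag. Locally on $X$ this deformation is induced by some $1+\varepsilon a$, and
then $\dot\phi-[a,\phi]\in\fn\otimes\Omega$. Hence $\dim Y\le h^0(\cW)$.

At the generic point of $X$, the centralizer of $\phi$ lies in $\fp$ and has
dimension $\on{rk}\fp/\fn$. So $[\fp,\phi]=\fn\otimes\Omega$ there, and $\cW$ is
the tangent space to the orbit of $\phi$, of dimension $2r$. It carries the
nondegenerate skew-symmetric Kirillov form
$$
\langle[a,\phi],w\rangle=\on{tr}(aw),
$$
with values in $\Omega$. This form is regular on $\cW$ at every point of $X$.
Indeed, $\on{tr}(aw)$ is regular when $a$ and $w$ are, and $\fn\otimes\Omega$ is
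isotropic since $\on{tr}(\fp\,\fn)=0$. We obtain an injection
$\cW\hookrightarrow\cW^\vee\otimes\Omega$, whence $\deg\cW\le2r(g-1)$.

The map $[\,\cdot\,,\phi]:\End M\to\cW$ is generically onto, and
$\cW\subset\End M\otimes\Omega$. By~\eqref{slopes}, the slopes of $\cW$ lie in
$[-R,2g-2+R]$. A semistable bundle $B$ with slope in this interval satisfies
$$
h^0(B)\le\tfrac12\deg B+(1+\tfrac R2)\on{rk}B.
$$
For slopes in $[0,2g-2]$ this follows from Clifford's
theorem~\cite[Theorem~2.1]{bgn}, whose proof is valid in any characteristic. For
the other slopes $h^0(B)=0$ or $h^1(B)=0$, and it is immediate. Summing over
the Harder--Narasimhan quotients, we get $h^0(\cW)\le r(g-1)+r(2+R)$.
\qed

\subsection{The upper bound}
\label{whit}
We normalize $f_E$ by its Whittaker expansion, see~\cite{fgkv}. A {\em Whittaker
datum} on $M$ is a complete flag $(M_i)$ with nonzero maps
$s_i:\Omega^{n-i}\to M_i/M_{i-1}$ whose zero divisors satisfy
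$D_1\le\dots\le D_n$. The extensions $M_{i+1}/M_{i-1}$ then define elements of
$H^1(\Omega)=\Fq$; let $\epsilon$ be their sum. Let $\lambda_x$ be the partition
formed by the multiplicities of $x$ in $D_n,\dots,D_1$. Set
$$
\delta(D)=\sum_{i<j}\deg(D_j-D_i),\qquad
w(D)=q^{-\delta(D)/2}\prod_x\mathsf s_{\lambda_x}(E_x),
$$
where $\mathsf s_\lambda(E_x)$ is the Schur function of the Frobenius eigenvalues.
Fix a nontrivial character $\psi$ of $\Fq$.

For any nonzero $s:\Omega^{n-1}\to M$, the value $f_E(M)$ is the sum of
$\psi(\epsilon)w(D)$ over the Whittaker data with $s_1=s$. Conversely, $w(D)$ is
the mean of $\psi(-\epsilon)f_E$ over the groupoid of bundles equipped with a
Whittaker datum with divisors $D$. By Riemann--Roch, this groupoid has mass
$q^{\delta(D)-T}$, where
$$
T=(g-1)\sum_{i<j}\big(2(j-i)-1\big).
$$
We write $d=\sum\deg D_i=\deg M-n(n-1)(g-1)$.

\begin{lem}
\label{norm}
We have $C^{-g}q^{-T}\le\|f_E\|_2^2\le C^gq^{-T}$.
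\end{lem}

\proof
We unfold as in the Rankin--Selberg method, and use Cauchy's identity. For each
$d$,
$$
\sum_{(M,s)}\frac{|f_E(M)|^2}{|\Aut(M,s)|}
=\sum_Dq^{\delta(D)-T}|w(D)|^2=q^{-T}\,[z^d]\,L(z,E\otimes E^\vee).
$$
The function $|f_E|$ is invariant under twists by line bundles, and has finite
support in each degree. So for large $d$ every $M$ in its support has
$q^{d-n^2(g-1)}-1$ nonzero maps $s$. Let $d\to\infty$ in a class modulo $n$. We
find that in every degree
$$
\sum_M\frac{|f_E(M)|^2}{|\Aut M|}
=q^{n^2(g-1)-T}\lim_{z\to1/q}(1-qz)L(z,E\otimes E^\vee).
$$
By Siegel's formula, the total mass of the bundles of a given degree is
$q^{n^2(g-1)}\zeta_X(2)\cdots\zeta_X(n)\lim_{z\to1/q}(1-qz)L(z,\mathbf 1)$. Hence
$$
\|f_E\|_2^2=q^{-T}\,\frac{L(q^{-1},\End_0E)}{\zeta_X(2)\cdots\zeta_X(n)},
$$
where $\End_0$ means traceless endomorphisms. The polynomial $L(z,\End_0E)$ has
degree $(n^2-1)(2g-2)$, and its inverse roots have absolute value $q^{1/2}$. So
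the numerator lies between $C^{-g}$ and $C^g$. The same is true of the
denominator.
\qed

\begin{thm}
\label{upper}
For every $X$ and $E$, and every $M\in\Bun_n^{\le R}(\Fq)$,
$$
|f_E(M)|\le C^gq^{\nu(M)/2}\|f_E\|_2\le C^gq^{n(n-1)(g+1+R)/4}\|f_E\|_2.
$$
\end{thm}

\proof
We compare $t_E$ with $f_E$. After a twist, $d$ is large and $M\in\cC_n$. The
first construction of~\cite[Section~3]{fgv} presents the trace of $\cF_{E,n}$ as
$\pm q^{-(nd-T)/2}$ times a sum of traces of $\cL_E$ weighted by $\psi$. (Here
$nd-T$ is the dimension of the stack $\tilde{\mathcal Q}$ used there.)
By~\cite{fgkv}, this sum is $q^{d(n-1)/2}f_E(M)$. The map $\cE_n^0\to\cC_n$ has
relative dimension $d-n^2(g-1)$, and both $\cF_{E,n}$ and $\Aut_E$ have weight
$0$. Therefore
$$
|t_E(M)|=q^{(d-n^2(g-1))/2}\,q^{-(nd-T)/2}\,q^{d(n-1)/2}\,|f_E(M)|
=q^{(T-n^2(g-1))/2}|f_E(M)|.
$$
Now~\eqref{trace} and Proposition~\ref{betti} give
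$|f_E(M)|\le C^gq^{(\nu(M)-T)/2}$. We conclude by Lemma~\ref{norm} and
Proposition~\ref{clifford}.
\qed

\section{Large values on hyperelliptic curves}
\label{hyper}

\subsection{The local systems}
\label{example}
Let $g\ge n(n+1)$. The equation $v^{n+1}-v=\theta^{n+1}$ defines a geometrically
irreducible cover of degree $n+1$ of the $\theta$-line $\BP^1$, unramified at
$\infty$. The polynomial $v^{n+1}-v$ has $n$ nondegenerate critical points, with
distinct nonzero critical values. So the cover has $n(n+1)$ branch points, and
each inertia group is generated by a transposition. The geometric monodromy
group is transitive and generated by transpositions, so it is $S_{n+1}$. Let
$E_0$ be the corresponding $n$-dimensional reflection representation of the
Galois group of $\Fq(\theta)$.

Let $\Delta\in\Fq[\theta]$ be the squarefree polynomial vanishing at the branch
points. Let $\beta\in\Fq[\theta]$ be irreducible of degree $2g+1-n(n+1)$. This
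degree exceeds $\deg\Delta$, so $\beta$ is prime to $\Delta$. Let
$\pi:X\to\BP^1$ be the hyperelliptic curve $y^2=\Delta(\theta)\beta(\theta)$. It
has genus $g$, and a rational point $x$ over $\infty$.

By Abhyankar's lemma, $E=\pi^*E_0$ is unramified on $X$. Since $\pi$ is ramified
at $\infty$ and $E_0$ is not, the geometric monodromy group of $E$ is still
$S_{n+1}$. So $E$ is geometrically irreducible. We keep this $X$ and $E$ until
the end of the section.

\subsection{The Galois period}
Let $\mathcal P=\sum_Vf_E(\pi^*V)/|\Aut V|$, the sum over the rank $n$ bundles of
degree $0$ on $\BP^1$.

\begin{prop}
\label{period}
We have $|\mathcal P|\ge C^{-g}q^{n(n-1)(g-1)/4-n(n+1)/2}\,\|f_E\|_2$.
\end{prop}

\proof
Let $\cA=\cO(g-1)$, so that $\pi^*\cA\simeq\Omega$. Define Whittaker data on $V$
as in~\ref{whit}, with $\cA$ in place of $\Omega$. They pull back to Whittaker
data on $\pi^*V$, with $\epsilon=0$ because $H^1(\BP^1,\cA)=0$. The groupoid of
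data with given divisors $D$ has mass $q^{\delta(D)-T_0}$, where
$$
T_0=\sum_{i<j}\big((j-i)(g-1)+1\big)=\frac T2+\binom n2\frac{g+1}2.
$$
Put $d=\deg V-\binom n2(g-1)$. Flicker's unfolding~\cite{fl} gives, for each $d$,
\begin{equation}\label{unfold}
\sum_{(V,s)}\frac{f_E(\pi^*V)}{|\Aut(V,s)|}
=\sum_Dq^{\delta(D)-T_0}\,w(\pi^*D),
\end{equation}
where $s:\cA^{n-1}\to V$ is nonzero and $\sum\deg D_i=d$. We recall the reason.
At each step of the Fourier expansion, averaging over the adelic columns of
$\BP^1$ leaves only the characters trivial on them. The nontrivial ones form a
single orbit of the general linear group over $\Fq(\theta)$. So only the data
coming from $\BP^1$ survive.

Since $\delta(\pi^*D)=2\delta(D)$, the right side of~\eqref{unfold} is $q^{-T_0}$
times the coefficient of $z^d$ in an Euler product. Let $\alpha_i$ be the
Frobenius eigenvalues of $E$ above a place of degree $e$, and let $\zeta=z^e$. By
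the identities of Cauchy and Littlewood, the Euler factor is
\begin{align*}
\textstyle\sum_\lambda\mathsf s_\lambda(\alpha)^2\zeta^{|\lambda|}
&=\textstyle\prod_{i,j}(1-\alpha_i\alpha_j\zeta)^{-1}&&\text{(split)},\\
\textstyle\sum_\lambda\mathsf s_\lambda(\alpha)\zeta^{|\lambda|}
&=\textstyle\prod_i(1-\alpha_i\zeta)^{-1}
\prod_{i<j}(1-\alpha_i\alpha_j\zeta^2)^{-1}&&\text{(inert)},\\
\textstyle\sum_\lambda\mathsf s_{2\lambda}(\alpha)\zeta^{|\lambda|}
&=\textstyle\prod_{i\le j}(1-\alpha_i\alpha_j\zeta)^{-1}&&\text{(ramified)}.
\end{align*}
These are the local factors of the Artin $L$-function of
$\on{Sym}^2E_0\oplus(\wedge^2E_0\otimes\chi_\pi)$, where $\chi_\pi$ is the
quadratic character of $\pi$. As $E_0$ is orthogonal, this representation is
$\mathbf 1\oplus\tau$, with $\pi^*\tau\simeq\End_0E$. So the Euler product equals
$$
\frac{L(z,\tau)}{(1-z)(1-qz)}.
$$
Here $L(z,\tau)$ is a polynomial dividing $L(z,\End_0E)$, whence
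$|L(q^{-1},\tau)|\ge C^{-g}$.

The central character of $f_E$ has finite order. Let $\deg V\to\infty$ through
multiples of a suitable integer, so that $\sum_Vf_E(\pi^*V)/|\Aut V|$ stays equal
to $\mathcal P$. Eventually every $V$ contributing to this sum has
$q^{d-\binom n2(g-1)+n}-1$ nonzero maps $s$. In the limit~\eqref{unfold} gives
$$
\mathcal P=\frac{L(q^{-1},\tau)}{1-q^{-1}}\,q^{-T_0+\binom n2(g-1)-n}
=\frac{L(q^{-1},\tau)}{1-q^{-1}}\,q^{-T/2+n(n-1)(g-1)/4-n(n+1)/2}.
$$
It remains to apply Lemma~\ref{norm}.
\qed

\subsection{Returning to the compact part}
The bundles $\pi^*V$ may be very unstable. The cost of moving them into the
compact part turns out to be at most $|\Aut V|$, up to a factor $C^gq^C$. Let
$\mathsf m$ be the maximum of $|f_E|$ on $\Bun_n^{\le n\cdot n!}(\Fq)$.

\begin{lem}
\label{return}
Let $M=L_1\oplus\dots\oplus L_n$, where the numbers $m_i=\deg L_i-\deg L_{i+1}$
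lie in $[0,2g-2]$. Then
$|f_E(M)|\le C^gq^{C+\sum_ii(n-i)m_i/2}\,\mathsf m$.
\end{lem}

\proof
View $f_E$ as an adelic function, an adelic matrix $\gamma$ defining the bundle
with lattices $\gamma_y\cO_y^n$. Let $\Pi$ be the representation of $\GL(n)$ over
the local field at $x$ generated by $f_E$. It is irreducible and unramified,
with Satake parameters of absolute value $1$. Its space $\Pi^I$ of
Iwahori-fixed vectors has dimension at most $n!$.

Let $\varpi$ be a uniformizer at $x$, and let
$t_i=\on{diag}(\varpi,\dots,\varpi,1,\dots,1)$ with $i$ entries $\varpi$. Let $U$
be the group of upper unitriangular matrices over $\cO_x$, with its probability
measure. The operators
$$
\mathsf U_i=q^{i(n-i)/2}\int_U\Pi(ut_i)\,du\qquad(1\le i<n)
$$
preserve $\Pi^I$. Under the isomorphism of $\Pi^I$ with the normalized Jacquet
module they become the actions of the $t_i$~\cite[Section~2]{ca}. So they commute,
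and their eigenvalues have absolute value $1$.

Let $\chi_i$ be the characteristic polynomial of $\mathsf U_i$. Multiplication by
$z^{-1}$ on $\BC[z]/(\chi_i)$ has $\ell^1$-norm at most $2^{n!}$ in the monomial
basis. Hence
$$
\on{Id}=\sum_{0\le j<n!}a_{ij}\mathsf U_i^{m_i+j},\qquad
\sum_j|a_{ij}|\le2^{n!\,m_i}\le C^g.
$$
Multiply these identities and apply them to $f_E$. Evaluate at a diagonal matrix
$\gamma$ representing $M$. The term with indices $(j_i)$ is $\prod_ia_{ij_i}$
times
$$
q^{\sum_ii(n-i)(m_i+j_i)/2}\int_Uf_E\Big(\gamma u\prod_it_i^{m_i+j_i}\Big)du.
$$
The matrix under the integral is upper triangular. So it defines an iterated
extension of line bundles, whose consecutive degrees differ by $j_i<n!$. The
slopes of such a bundle lie between the least and the greatest of these degrees.
Thus it belongs to $\Bun_n^{\le n\cdot n!}$, and the integral has absolute value
at most $\mathsf m$.
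\qed

\begin{thm}
\label{lower}
For every $q$ with $p>2n$ and every $g\ge n(n+1)$, the pair $(X,E)$
of~\ref{example} satisfies
$$
|f_E(M)|\ge C^{-g}q^{n(n-1)g/4-C}\,\|f_E\|_2
$$
for some $M\in\Bun_n^{\le n\cdot n!}(\Fq)$.
\end{thm}

\proof
Let $V=\bigoplus\cO(a_i)$ with $a_1\ge\dots\ge a_n$. If
$2(a_i-a_{i+1})>2g-2$ for some $i$, then there are no nontrivial extensions of
the last $n-i$ summands of $\pi^*V$ by the first $i$. In this case
$f_E(\pi^*V)=0$ by cuspidality. So $\mathcal P$ has at most $g^{n-1}$ nonzero
terms, and Lemma~\ref{return} applies to each, with $m_i=2(a_i-a_{i+1})$.

We have $\sum_ii(n-i)m_i/2=\sum_{i<j}(a_i-a_j)$. The unitriangular automorphisms
show that $|\Aut V|\ge q^{\sum_{i<j}(a_i-a_j)}$. Hence
$|\mathcal P|\le C^gq^C\mathsf m$, and Proposition~\ref{period} finishes the proof.
\qed

\begin{cor}
Formula~\eqref{main} holds for $p>2n$, $R\ge n\cdot n!$ and $g\ge n(n+1)$.
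\end{cor}

\proof
Combine Theorems~\ref{upper} and~\ref{lower}.
\qed

\section{A conjecture}
The number $\binom n2$ entered Proposition~\ref{clifford} as half the dimension of
the regular nilpotent orbit. This suggests the answer for a split semisimple
group $G$ with $r$ positive roots. Define $\mathsf S_{G,R}(q,g)$ as in the
Introduction, using the unramified generic cuspidal eigenforms with
geometrically irreducible parameter. The compact part now consists of the
$G$-bundles whose Harder--Narasimhan coweight pairs with every root to at most
$R$.

\begin{conj}
\label{other}
If $p$, $R$ and $g$ are large enough in terms of $G$, then
$\log_q\mathsf S_{G,R}(q,g)=rg/2+O_{G,R}(1+g/\log q)$.
\end{conj}

\end{document}
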